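# Boundary Harnack inequalities for the fractional $p$-Laplacian in arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a scale-invariant boundary Harnack inequality for the fractional $p$-Laplacian in every open subset of $\mathbb R^n$, for all $0<s<1$ and $1<p<\infty$. The constant does not depend on the set, and measurable kernels are allowed. For $p\ge2$, the quotient of two positive solutions is Hölder continuous up to the boundary, with constants depending only on $n,s,p$. For $1<p<2$, the quotient has a uniform logarithmic modulus of continuity, and we show that no uniform Hölder estimate holds when $n\ge2$. The positive results use neither gradient estimates nor a Harnack inequality for the linearized operator.

## 1. Introduction and statement of main results

A boundary Harnack inequality says that two positive solutions vanishing on the same part of the boundary decay there at the same rate. For the $p$-Laplacian in Lipschitz domains, this inequality and the Hölder continuity of the quotient are due to Lewis and Nyström [LN]. Nyström [N] recently proved both for the fractional $p$-Laplacian, when $2\le p<2/(1-s)$ and the domain is sufficiently flat in the sense of Reifenberg. Our aim is to remove these restrictions and to determine when the Hölder estimate survives.

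Let $n\ge1$, $0<s<1$, $1<p<\infty$, and $J_p(t)=|t|^{p-2}t$. We consider
$$\mathcal Fu(x)=\operatorname{PV}\int_{\mathbb R^n}J_p(u(x)-u(y))\,k(x,y)\,dy,$$
where $k$ is measurable and symmetric, and $\Lambda^{-1}\le k(x,y)|x-y|^{n+sp}\le\Lambda$. The size of a function at scale $r$, including its tail, is
$$\|f\|_r=\Big(r^{sp}\int_{\mathbb R^n}\frac{|f(y)|^{p-1}}{(r+|y|)^{n+sp}}\,dy\Big)^{1/(p-1)},\qquad \|f\|=\|f\|_1 .$$

Let $\Omega\subset\mathbb R^n$ be **any** open set, and put $D=\Omega\cap B_1$. A *positive solution* is a nontrivial function $u\ge0$ on $\mathbb R^n$ that solves $\mathcal Fu=0$ in $D$ and vanishes on $B_1\setminus\Omega$, in the weak sense of Section 2. Statements for other balls follow by translation and dilation.

**Theorem 1.1.** *There are $c,C>0$, depending only on $n,s,p,\Lambda$, with the following property. Let $v\ge0$ be a nontrivial subsolution in $D$ vanishing on $B_1\setminus\Omega$. Let $u$ be a nontrivial supersolution in $D$ with $u\ge0$ in $B_1$ and $\|u_-\|\le c\|u\|$. Then*
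$$\frac{v}{\|v\|}\le C\frac{u}{\|u\|}\qquad\text{in }B_{1/2}.$$
*In particular, positive solutions satisfy $u(x)/v(x)\le C^2u(y)/v(y)$ for all $x,y\in\Omega\cap B_{1/2}$.*

For the continuity of the quotient we assume one of the following.

- **(A)** $k(x,y)=|x-y|^{-n-sp}$, and $\Omega$ is arbitrary.
- **(B)** $k$ is arbitrary, and $\Omega\cap B_r(x)$ contains a ball of radius $\kappa_0r$ whenever $x\in\Omega\cap B_{1/2}$ and $0<r<1/2$.

**Theorem 1.2.** *Assume* (A) *or* (B)*, and let $u,v$ be positive solutions. For $x,y\in\Omega\cap B_{1/2}$,*
$$\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C|x-y|^\alpha\qquad\text{if }p\ge2,\tag{1.1}$$
$$\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C\Big(\log\frac2{|x-y|}\Big)^{-\alpha}\qquad\text{if }1<p<2.\tag{1.2}$$
*Under* (A)*, the constants $C,\alpha>0$ depend only on $n,s,p$. Under* (B)*, they also depend on $\Lambda$ and $\kappa_0$.*

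**Theorem 1.3.** *Let $1<p<2$, $sp<n$, and $k(x,y)=|x-y|^{-n-sp}$. There are no $C,\alpha>0$ for which* (1.1) *holds for all open sets $\Omega$ and all positive solutions.*

The condition $sp<n$ is automatic here when $n\ge2$. In these dimensions, the Hölder estimate for the fractional $p$-Laplacian therefore holds uniformly over all open sets **if and only if $p\ge2$**.

**Remark 1.4.** Theorems 1.1 and 1.2 contain [N, Theorem 1.1]. Condition (B) covers Lipschitz and NTA domains. Under (A), the quotient has a limit at every point of $\partial\Omega\cap B_{1/2}$, for every $p>1$.

**Remark 1.5.** If a solution $v$ is nonnegative only in $B_1$, then $v_+$ is a subsolution in $D$. Theorem 1.1 thus gives two-sided comparison for sign-changing solutions with small negative tails, as asked in [N, Remark 1.7].

### 1.1. Relation to the literature

For the fractional Laplacian, boundary comparison was proved by Bogdan [B] in Lipschitz domains and by Song and Wu [SW] in general open sets. Bogdan, Kulczycki, and Kwaśnicki [BKK] obtained a constant independent of the set, together with the existence of boundary limits of quotients. These results were extended to other linear operators in [BKuK, CC, JK]. Ros-Oton and Serra [RS] gave an analytic proof of comparison in open sets and proved Hölder continuity of the quotient in Lipschitz domains. Our normalization by $\|u\|$ follows theirs. We have not found (1.1) for arbitrary open sets in the literature even when $p=2$.

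For $p\ne2$, the quotient of a solution by the $s$-th power of the distance to the boundary is Hölder continuous in $C^{1,1}$ domains [IMS, IM]. Ataei [A] proved a global comparison for mutually comparable exterior data. Li and Wang [LW] proved a qualitative strong comparison principle for all $s$ and $p$. The closest work is [N], where the restrictions on $p$ and $\Omega$ come from interior $C^{1,\alpha}$ estimates and from gradient non-degeneracy.

We use several known devices:

- the favourable interaction between positive and negative parts in non-local energy estimates [CCV];
- the vanishing of solutions under strong absorption, as in [DV];
- the logarithmic test function of [DKP];
- the selection of scales in Pliss's lemma [P];
- the capacitary term produced by small holes [CM, F].

### 1.2. Convention on constants

Constants $c,C,N$ may change from line to line. They depend only on $n,s,p,\Lambda$, on $\kappa_0$ under (B), and on parameters already fixed. We write $X\asymp Y$ if $cY\le X\le CY$, and we put $\beta=sp/(p-1)$.

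### 1.3. Outline of the proofs

If $u$ exceeds $v$ on a substantial set, non-locality produces an absorption term for $(v-u)_+$. This forces $(v-u)_+$ to vanish in a smaller ball as soon as it is small on average. The resulting comparison principle loses a power, but it suffices for Theorem 1.1 and (1.2).

For (1.1) we need an estimate that is linear in the oscillation of $u/v$. We prove it in weak $L^Q$ rather than in $L^\infty$. Passing to a smaller ball costs a factor $C^{1/Q}$, while a favourable scale gains $e^{-cA/Q}$, with $A$ as large as we wish. The comparison principle is then used only once, at the last scale.

For $p<2$, the derivative $J_p'$ is infinite at zero. Two distant regions on which $v$ has the same constant value are then strongly coupled. This carries oscillation across many scales and leads to Theorem 1.3.

### 1.4. Organization of the paper

Section 2 fixes the weak formulation. Section 3 proves the comparison principle and Theorem 1.1. Sections 4 and 5 prove (1.2) and (1.1), respectively. Section 6 proves Theorem 1.3, and Section 7 lists what remains open.

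## 2. Weak solutions and basic estimates

We write $\Delta f=f(x)-f(y)$, $\hat f=\max\{f(x),f(y)\}$, $d\nu=k\,dx\,dy$, and
$$\mathcal E(f,\varphi)=\tfrac12\iint J_p(\Delta f)\,\Delta\varphi\,d\nu .$$
Sub- and supersolutions belong to $W^{s,p}_{\rm loc}(B_1)$ and have $\|f\|<\infty$. A *subsolution* in an open set $O\subset B_1$ satisfies $\mathcal E(f,\varphi)\le0$ for $0\le\varphi\in C_0^\infty(O)$. A *supersolution* satisfies the reverse inequality. As in [N], $f$ *vanishes on* $B_1\setminus\Omega$ if $\eta f\in W_0^{s,p}(D)$ for all $\eta\in C_0^\infty(B_1)$. Inequalities and suprema are understood almost everywhere. Solutions are continuous in $D$ [DKP].

Let $v\ge0$ vanish on $B_1\setminus\Omega$. Suppose that $\varphi\in W^{s,p}(\mathbb R^n)$ has compact support in $B_1$ and $0\le\varphi\le Cv$. By the order ideal property of $W^{s,p}_0(D)$, the function $\varphi$ is an admissible test function in $D$.

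For $a,t\ge0$, put $\Phi_a(t)=(a+t)^{p-2}t$. This function is increasing and doubling in $t$, and
$$|J_p(a)-J_p(b)|\asymp\Phi_{|a|}(|a-b|)\asymp(|a|+|b|)^{p-2}|a-b| .$$

**Lemma 2.1.** *Let $v\ge0$ be a subsolution in $D$ vanishing on $B_1\setminus\Omega$, and let $l\ge0$. Then $f=(v-l)_+$ is a subsolution in $B_1$, and $\sup_{B_{3/4}}f\le C\|f\|$.*

*Proof.* Let $0\le\varphi\in C_0^\infty(B_1)$ and $\chi=\min\{f/\varepsilon,1\}$. If $v(x)\ge v(y)$, then
$$J_p(\Delta v)\Delta(\varphi\chi)\ge\chi(x)J_p(\Delta f)\Delta\varphi.$$
Test with $\varphi\chi$ and let $\varepsilon\to0$. This gives $\mathcal E(f,\varphi)\le0$.

Local boundedness [DKP, Theorem 1.1] (see also [C]) bounds the supremum of $f$ on a ball by its $L^p$ mean on the doubled ball plus its tail. For $\rho<\rho'<1$, it yields
$$\sup_{B_\rho}f\le C(\rho'-\rho)^{-N}\Big(\big(\sup_{B_{\rho'}}f\big)^{1/p}\|f\|^{1-1/p}+\|f\|\Big).$$
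Young's inequality and the usual iteration over radii finish the proof. ∎

## 3. A localized comparison principle

In this section, $v\ge0$ is a subsolution in $D$ that vanishes on $B_1\setminus\Omega$ and has $\|v\|\le C$. The function $u$ is a supersolution in $D$ with $u\ge0$ in $B_1$. Put
$$z=v-u,\qquad H(x,y)=J_p(\Delta v)-J_p(\Delta u),\qquad \ell=\max\{1,p-1\},\qquad\sigma=\min\{1,p-1\}.$$
For $x\in B_{3/4}$, Lemma 2.1 gives $|\Delta v|\le C+v(y)$. If $f\ge0$ and $\|f\|\le C$, Hölder's inequality therefore gives
$$c\|f\|^\ell\le\int\frac{\Phi_{|\Delta v|}(f(y))}{(1+|y|)^{n+sp}}\,dy\le C\|f\|^\sigma .\tag{3.1}$$

**Proposition 3.1.** *Let $0<\lambda\le1$. Suppose that, for almost every $x\in B_{3/4}$ with $z(x)>0$,*
$$\int_{B_1^c}Hk\,dy+\frac12\int_{B_1\cap\{z\le0\}}Hk\,dy\ge\lambda.\tag{3.2}$$
*If $\varepsilon:=\|z_+\mathbf 1_{B_1}\|\le c\lambda^N$, then $v\le u$ in $B_{1/2}$.*

The second integrand in (3.2) is nonnegative.

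*Proof. Step 1: an energy estimate.* Let $\frac12<\rho'<\rho\le\frac34$ and $d=\rho-\rho'$. Suppose that $z\le M\le C$ in $B_\rho$ and that, for a small fixed $c_1$,
$$\int_{B_1\setminus B_\rho}\Phi_{|\Delta v|}(z_+(y))\,k\,dy\le c_1\lambda\qquad(x\in B_{\rho-d/2}).\tag{3.3}$$
Choose $0\le\psi\le M$ with Lipschitz constant $2M/d$, equal to $0$ on $B_{\rho'}$ and to $M$ outside $B_{\rho-d/2}$. For $l\ge0$, put
$$g=(z-\psi-l)_+\mathbf 1_{B_\rho},\qquad A(l)=|\{g>0\}|.$$
Then $0\le g\le\min\{v,M\}$. Double integrals below are over $B_\rho^2\cap\{\hat g>0\}$.

Subtract the two weak inequalities and test with $g^\ell$. By (3.2) and (3.3),
$$\iint H^*\Delta(g^\ell)\,d\nu+\lambda\int g^\ell\le0,$$
where $H^*=H/2$ if $\min\{z(x),z(y)\}\le0$, and $H^*=H$ otherwise.

Write $a=|\Delta v|$, $b=|\Delta\psi|$, and $e=|\Delta g|$. Then $|\Delta(g^\ell)|\asymp e\hat g^{\ell-1}$. If $|\Delta(z-\psi)|\ge2b$, then $\Delta z\,\Delta g\ge0$ and $|\Delta z|\ge e/2$. Otherwise $|\Delta z|\le3b$ and $e\le2b$. Hence
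$$I+\lambda\int g^\ell\le C\iint\Phi_a(b)\,b\,\hat g^{\ell-1}d\nu,\qquad I:=\iint\Phi_a(e)\,e\,\hat g^{\ell-1}d\nu .\tag{3.4}$$
If $p\le2$, the integrand on the right is at most $b^p$. If $p>2$, it is at most $\delta a^p\hat g^{\ell+1}+C_\delta b^p$ for every $\delta>0$. Also $\iint b^pd\nu\le Cd^{-sp}M^pA(l)$.

To estimate $Y=\iint a^p\hat g^{\ell+1}d\nu$, test the inequality for $v$ with $vg^{\ell+1}$. Since $v\le C$ in $B_\rho$ and $\ell+1\ge p$,
$$Y\le C\iint a^{p-1}e\,\hat g^\ell d\nu+Cd^{-n-sp}M^pA(l).$$
Where $e\le\delta a\hat g$, the integrand is absorbed into $Y$. Elsewhere $(a+e)\hat g\le C_\delta e$, so the integrand is at most $C_\delta\Phi_a(e)e\hat g^{\ell-1}$. Thus $Y\le CI+Cd^{-n-sp}M^pA(l)$. Together with (3.4), this gives
$$I+Y+\lambda\int g^\ell\le Cd^{-n-sp}M^pA(l).\tag{3.5}$$

Distinguishing the cases $e\le a\hat g$ and $e>a\hat g$, we find
$$|\Delta(g^2)|^p\le Ca^p\hat g^{\ell+1}+C\Phi_a(e)e\hat g^{\ell-1}.$$
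The space $W^{s,p}(B_\rho)$ embeds in $L^{p\chi}(B_\rho)$ for some $\chi>1$. Hence (3.5) gives, for $h>0$,
$$A(l+h)\le C\big(d^{-n-sp}h^{-2p}A(l)\big)^\chi,\qquad A(l+h)\le\frac{Cd^{-n-sp}M^p}{\lambda h^\ell}A(l).\tag{3.6}$$

*Step 2: a first supremum bound.* We recall Stampacchia's lemma [S, Lemme 4.1]. If $A(l+h)\le Bh^{-\gamma}A(l)^{1+\delta}$ for all $l\ge l_0$ and $h>0$, then $A(l_0+h_0)=0$, where $h_0^\gamma=C(\gamma,\delta)BA(l_0)^\delta$.

Take $\rho=3/4$, $\rho'=2/3$, and $M=C$. Condition (3.3) follows from (3.1). Since $A(\sqrt\varepsilon)\le C\varepsilon^{(p-1)/2}$, the first inequality in (3.6) gives $z\le M_0:=C\varepsilon^\theta$ in $B_{2/3}$, for some $\theta>0$.

*Step 3: iteration.* Take the geometric mean of the inequalities in (3.6), with weights $\tau$ and $1-\tau$. Since $p>\ell$, we can fix $\tau>0$ so small that $p(1-\tau)>\ell(1-\tau)+2p\chi\tau$. Stampacchia's lemma with $l_0=0$ gives constants $\theta',N'>0$ such that
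$$z\le C(d\lambda)^{-N'}M^{1+\theta'}\qquad\text{in }B_{\rho'}.\tag{3.7}$$
Put $\rho_j=\frac12+\frac16 2^{-j}$ and $M_j=M_0L^{-j}$, where $L^{\theta'}\ge2^{N'}$ and $L^\sigma\ge2^{sp+1}$. Suppose that $z\le M_i$ in $B_{\rho_i}$ for all $i\le j$. For $(\rho,\rho')=(\rho_j,\rho_{j+1})$, the left side of (3.3) is at most
$$C\varepsilon^\sigma+C\sum_{i<j}2^{isp}M_i^\sigma\le C(\varepsilon^\sigma+M_0^\sigma).$$
If $\varepsilon\le c\lambda^N$ with $N$ large, then (3.3) holds, and (3.7) gives $z\le M_{j+1}$ in $B_{\rho_{j+1}}$. Let $j\to\infty$. ∎

**Corollary 3.2.** *If also $\|u\|\le C$ and $\|(v-u)_+\|\le c\|(u-v)_+\|^N$, then $v\le u$ in $B_{1/2}$.*

*Proof.* Let $z(x)>0$. If $z(y)\le0$, then $H\ge c\Phi_{|\Delta v|}(z_-(y))$. Otherwise $H\ge-C\Phi_{|\Delta v|}(z_+(y))$. By (3.1), the left side of (3.2) is at least $c\|z_-\|^\ell-C\|z_+\|^\sigma$. Apply Proposition 3.1 with $\lambda=c\|z_-\|^\ell$. ∎

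*Proof of Theorem 1.1.* Normalize $\|u\|=1$ and $\|v\|=\varepsilon$. If $\varepsilon$ and $\|u_-\|$ are small, then $\|(u-v)_+\|\ge c$ and $\|(v-u)_+\|\le C(\varepsilon+\|u_-\|)$. Corollary 3.2 applies with a fixed $\varepsilon$. ∎

Taking $\Omega=\mathbb R^n$ and $v=1$ recovers the weak Harnack inequality. If $f$ is a supersolution in $B_1$ and $f\ge0$ there, then
$$\|f\|\le C\big(\inf_{B_{1/2}}f+\|f_-\|\big).\tag{3.8}$$
In particular, positive solutions are strictly positive in $D$.

**Corollary 3.3.** *There is $\theta>0$ such that positive solutions with $\|u\|\asymp\|v\|\asymp T$ satisfy, for $t\asymp1$,*
$$\sup_{\Omega\cap B_{1/2}}|u/v-t|\le C\big(\|u-tv\|/T\big)^\theta .$$

*Proof.* Let $T=1$ and $\varepsilon=\|u-tv\|$. By Theorem 1.1 we may assume that $\varepsilon$ is small. We have $\|(u-(t+\eta)v)_+\|\le\varepsilon$ and $\|((t+\eta)v-u)_+\|\ge c\eta-C\varepsilon$. Corollary 3.2, with the roles of the functions exchanged, gives $u\le(t+\eta)v$ for $\eta=C\varepsilon^{1/N}$. The lower bound is symmetric. ∎

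## 4. Dyadic scales and the range $1<p<2$

We first set up notation for both parts of Theorem 1.2, and then prove (1.2).

### 4.1. Preliminaries

Fix a point of $\Omega\cap B_{1/2}$ and move it to the origin. After a dilation, the equation and the zero condition hold in $B_8$. Normalize $\|u\|=\|v\|=1$. By Theorem 1.1, $q=u/v\asymp1$ in $\Omega\cap B_4$. Put $r_j=2^{-j}$ and $B^j=B_{r_j}$. It suffices to bound
$$\operatorname{osc}_K:=\operatorname{osc}_{\Omega\cap B^K}q$$
for large $K$, by $C2^{-\alpha K}$ if $p\ge2$ and by $CK^{-\alpha}$ if $p<2$. Define
$$T_j=\|v\|_{r_j},\qquad m_j=r_j^{-sp}T_j^{p-1},\qquad\theta_j=\frac{m_{j+1}}{m_j}-1,\qquad d\pi_j=\frac{r_j\,dy}{(r_j+|y|)^{n+sp+1}}.$$
Then $m_0=1$ and $0\le\theta_j\le C$. Moreover $\|u\|_{r_j}\asymp T_j$, we have $u+v\le CT_j$ on $B^j$, and
$$\int v^{p-1}d\pi_j\asymp\theta_jm_j.\tag{4.1}$$
Under (B), apply (3.8) in a ball of radius $\kappa_0r_j$ contained in $\Omega\cap B^j$. With (4.1), this gives
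$$\theta_j\ge c\qquad\text{under (B).}\tag{4.2}$$

Now assume (A), and put $a_j=\|u\|_{r_j}/T_j$. For $t\asymp1$ and $|x|<\frac34r_j$, put $\xi=tv(x)$ and
$$\Sigma_j(t,x)=\int_{(B^j)^c}\frac{J_p(\xi-u(y))-J_p(\xi-tv(y))}{|x-y|^{n+sp}}\,dy .$$
By the monotonicity of $J_p$,
$$\pm\int_{(B^j)^c}\big(J_p(\Delta u)-J_p(t\Delta v)\big)k\,dy\ge\pm\Sigma_j(t,x)\qquad\text{if }\pm(u-tv)(x)>0.\tag{4.3}$$
Replace $\xi$ by $0$, and replace $\mathbf 1_{(B^j)^c}|x-y|^{-n-sp}$ by $(r_j+|y|)^{-n-sp}$. This gives
$$\big|\Sigma_j(t,x)-m_j(t^{p-1}-a_j^{p-1})\big|\le C\int|u^{p-1}-(tv)^{p-1}|\,d\pi_j+C\int\frac{e(y)\,dy}{(r_j+|y|)^{n+sp}},\tag{4.4}$$
where $e=|J_p(\xi-u)-J_p(\xi-tv)+J_p(u)-J_p(tv)|$.

### 4.2. Proof of (1.2)

Let $p<2$ and $\theta=K^{-1/2}$. We distinguish two cases.

*Case 1: $\theta_j\le\theta$ for some $j\in[K,2K]$.* By (4.2) we may assume (A). From (4.1), $q\asymp1$, and $r_j\le\theta$, we get $\int(u+v)^{p-1}d\pi_j\le C\theta m_j$.

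Since $J_p$ is $(p-1)$-Hölder continuous, $e\le C\min\{T_j,u+v\}^{p-1}$. Split the last integral in (4.4) at $|y|=Rr_j$. The right side of (4.4) is then at most $Cm_j(R\theta+R^{-sp})$. A suitable $R$ makes this $Cm_j\theta^b$, with $b>0$.

Take $t=a_j\pm\eta$ with $\eta\ge C\theta^b$. After rescaling to the unit ball and dividing by $T_j$, (4.3) gives (3.2) with $\lambda=c\eta$. Also $\varepsilon\le C\theta^{1/(p-1)}$. Proposition 3.1 therefore applies with $\eta$ a small power of $\theta$, and $\operatorname{osc}_{j+1}\le CK^{-\alpha}$.

*Case 2: $\theta_j>\theta$ for all $j\in[K,2K]$.* Put $L=\lceil K^{3/4}\rceil$. For $K\le j<2K-L$, write $r=r_{j+L}$ and $T=T_{j+L}$. Then
$$\|(u+v)\mathbf 1_{(B^j)^c}\|_r\le C(m_j/m_{j+L})^{1/(p-1)}T\le\varepsilon T,\qquad\varepsilon=Ce^{-cK^{1/4}}.$$
Let $\underline q$ and $\bar q$ be the infimum and supremum of $q$ on $\Omega\cap B^j$. One of the functions $(\bar qv-u)\mathbf 1_{B^j}$ and $(u-\underline qv)\mathbf 1_{B^j}$ has $\|\cdot\|_r\ge cT\operatorname{osc}_j$. Suppose it is the first, the other case being symmetric. For $t=\bar q-\eta$,
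$$\|(u-tv)_+\|_r\le C(\eta+\varepsilon)T,\qquad\|(tv-u)_+\|_r\ge(c\operatorname{osc}_j-C\eta)T.$$
Corollary 3.2 with $\eta=c\operatorname{osc}_j^N$ gives
$$\operatorname{osc}_{j+L+1}\le\operatorname{osc}_j-c\operatorname{osc}_j^N\qquad\text{unless }\operatorname{osc}_j^N\le C\varepsilon.$$
There is room for $cK^{1/4}$ such steps. Hence $\operatorname{osc}_{2K}\le CK^{-1/(4N)}$. ∎

## 5. Hölder continuity for $p\ge2$

Throughout this section $p\ge2$ and $G=|\Delta u|+|\Delta v|$. We first prove an energy inequality and an iteration lemma. We then apply them in two regimes of scales.

### 5.1. An energy inequality for differences

**Lemma 5.1.** *Let $u,v$ be positive solutions relative to $B_2$, and let $t\asymp1$. Put $S^f=\sup_{B_1}f$, and suppose that $\|u-S^u\|+\|v-S^v\|\le C\omega$ for some $\omega>0$. Define*
$$\phi=\omega+(S^u-u)+(S^v-v),\qquad z=\pm(u-tv),\qquad H=\pm\big(J_p(\Delta u)-J_p(t\Delta v)\big).$$
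*If $\Gamma>0$ and $\int_{B_1^c}Hk\,dy\ge\Gamma\phi(x)^{p-2}$ on $B_{3/4}\cap\{z>0\}$, then*
$$\Gamma\int_{B_{1/2}}z_+\phi^{p-2}\le C\int_{B_1}z_+^2\phi^{p-2}.$$

*Proof.* Put $w=z_+$, $\zeta=\min\{1,(3-4|x|)_+\}$, $\eta=\zeta^{n+p}$, and $f=w\eta$. Write
$$X=\iint G^{p-2}|\Delta f|^2d\nu,\qquad Z=\int_{B_1}w^2\phi^{p-2},$$
with double integrals over $B_1^2$. We have $H\asymp G^{p-2}\Delta z$ in absolute value, with the same sign, and
$$\Delta z\,\Delta(w\eta^2)\ge|\Delta f|^2-w(x)w(y)|\Delta\eta|^2.$$
Testing with $w\eta^2$ therefore gives
$$cX+\Gamma\int w\eta^2\phi^{p-2}\le C\iint G^{p-2}w(x)w(y)|\Delta\eta|^2d\nu.\tag{5.1}$$

We next prove a Hardy inequality. With $\check f=\min\{f(x),f(y)\}$, it reads
$$\iint G^p\check f^2\hat\phi^{-2}d\nu\le C(X+Z).\tag{5.2}$$
By Lemma 2.1, $v$ is a subsolution in $B_1$. Test with $f^2/\phi_v$, where $\phi_v=\omega+S^v-v\le\phi$. For $a\ge b>0$ and $\tau=(a-b)/a$,
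$$(a-b)\Big(\frac{f_1^2}a-\frac{f_2^2}b\Big)\le\tau(f_1^2-f_2^2)-\tau^2f_2^2\le3(f_1-f_2)^2-\tfrac12\tau^2f_2^2.$$
Use this with $a,b$ the two values of $\phi_v$. For $y\notin B_1$, use
$$J_p(v(y)-v(x))\le C\phi_v(x)^{p-1}+C|v(y)-S^v|^{p-1}.$$
These exterior pairs contribute at most $CZ$. We obtain (5.2) with $|\Delta v|$ in place of $G$. The same argument applies to $u$.

It remains to bound the right side of (5.1). Put $\varsigma=|\Delta\zeta|/\hat\zeta$. Where $\varsigma\ge1/2$, we have $|x-y|\ge\hat\zeta/8$, so $|\Delta\eta|^2k\le C$. Since $G\le\phi(x)+\phi(y)$, these pairs contribute at most
$$C\int_{B_1}w\int_{B_1}w\phi^{p-2}\le CZ.$$
Here we used Cauchy–Schwarz, $\phi\ge\omega$, and $\int_{B_1}\phi^{p-2}\le C\omega^{p-2}$.

Where $\varsigma<1/2$, we have $\eta(x)\asymp\eta(y)$. For any $\delta,\delta'>0$,
$$w(x)w(y)|\Delta\eta|^2\le\delta|\Delta f|^2+C_\delta\check f^2\varsigma^2,\qquad G^{p-2}\varsigma^2\le\delta'G^p\hat\phi^{-2}+C_{\delta'}\hat\phi^{p-2}\varsigma^p.$$
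Moreover $\check f^2\hat\phi^{p-2}\varsigma^p\le\big((w^2\phi^{p-2})(x)+(w^2\phi^{p-2})(y)\big)|\Delta\zeta|^p$, whose integral is at most $CZ$. Choose $\delta$ and then $\delta'$ small, use (5.2), and absorb $X$. ∎

### 5.2. An iteration lemma

Let $q$ be a measurable function, let $\mu_0,\dots,\mu_K$ be finite measures with masses $|\mu_j|$, and let $0<\vartheta<1$. Put
$$R_j^\pm(t)=\vartheta^j+\sum_{i\le j}\vartheta^{j-i}\int(\pm(q-t))_+d\mu_i,\qquad M_j=\sum_{i\le j}\vartheta^{j-i}|\mu_i|.$$

**Lemma 5.2.** *Let $C_0\ge3$, $\gamma>0$, and $a_0,\dots,a_K\in\mathbb R$. Suppose that $|q|,|a_0|,|\mu_j|\le C_0$ and $\mu_{j+1}\le C_0\mu_j$. Suppose also that, for both signs and all $j<K$,*
$$\pm(a_{j+1}-t)\le C_0R_j^\pm(t)\qquad\text{whenever }\pm(t-a_j)\ge0.\tag{5.3}$$
*Let $\mathcal G\subset\{0,\dots,K-1\}$ have at least $\gamma K$ elements. For $j\in\mathcal G$, all $t$, and both signs, suppose that*
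$$\big[\pm(t-a_j)-C_0\big(R_j^\pm(t)+\iota_jR_j^\mp(t)\big)\big]\int(\pm(q-t))_+d\mu_{j+1}\le C_0\int(\pm(q-t))_+^2d\mu_j,\tag{5.4}$$
*where $\iota_j\in\{0,1\}$ and $\iota_jM_j\le1/(100C_0)$. Then some $j\in\mathcal G$ satisfies*
$$R_j^+(a_j)+R_j^-(a_j)\le C2^{-\alpha K},$$
*with $C,\alpha>0$ depending only on $C_0,\vartheta,\gamma$.*

*Proof.* We choose $\kappa$ small, then $A$ large, then $Q$ large. Terms $o(1)$ tend to zero as $Q\to\infty$, uniformly in $j$. Start with $c_0=0$ and $\epsilon_0=Q^3$, and continue as follows.

- If $j\notin\mathcal G$, put $c_{j+1}=c_j$ and $\epsilon_{j+1}=C_0^{1/Q}\epsilon_j$.
- If $j\in\mathcal G$, put $\epsilon_{j+1}=e^{-A/(6Q)}\epsilon_j$. Put $c_{j+1}=c_j-A\epsilon_j/Q$ if $a_j\le c_j$, and $c_{j+1}=c_j+A\epsilon_j/Q$ otherwise.

We prove by induction that
$$\mu_j\{|q-c_j|>\tau\epsilon_j\}\le\tau^{-Q}\quad(\tau>0),\qquad|a_j-c_j|\le3\epsilon_j.\tag{5.5}$$
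This is clear for $j=0$. Assume it up to $j$.

*The tails.* For $i=j-l$, the construction gives $\epsilon_i\le e^{Al/Q}\epsilon_j$ and
$$\pm c_i+(1+\kappa)\epsilon_i\le\pm c_j+(1+\kappa+D_l)\epsilon_j,\qquad D_l=3\tfrac{Al}Qe^{Al/Q}.$$
By (5.5), $\int(|q-c_i|-(1+\kappa)\epsilon_i)_+d\mu_i\le(1+\kappa)^{1-Q}\epsilon_i$. Also $\vartheta^j\le Q^{-3}\epsilon_j$. Summing over $i$, we get for every real $\tau$
$$R_j^\pm(c_j\pm\tau\epsilon_j)\le\big(M_j(1+\kappa-\tau)_++o(1)\big)\epsilon_j.\tag{5.6}$$
Since $D_l\le1/2$ for $l\le Q/(10A)$, the same sum gives $R_j^\pm(c_j\pm2\epsilon_j)\le Q^{-2}\epsilon_j$. By (5.3),
$$\min\{a_j,c_j-2\epsilon_j\}-C_0Q^{-2}\epsilon_j\le a_{j+1}\le\max\{a_j,c_j+2\epsilon_j\}+C_0Q^{-2}\epsilon_j.$$
Under either updating rule, this implies $|a_{j+1}-c_{j+1}|\le3\epsilon_{j+1}$.

*The distribution function.* If $j\notin\mathcal G$, the first part of (5.5) at $j+1$ follows from $\mu_{j+1}\le C_0\mu_j$. Let $j\in\mathcal G$. By symmetry, assume $a_j\le c_j$, and put $X=(q-c_j)/\epsilon_j$.

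Use (5.4) at $t=c_j+\tau\epsilon_j$ for $\tau\ge1-\kappa$, and at $t=c_j-\tau\epsilon_j$ for $\tau\ge4$. By (5.6), the bracket is at least $\tau\epsilon_j/8$ in both cases. Hence, for these $\tau$,
$$\frac\tau8\int(\pm X-\tau)_+d\mu_{j+1}\le C_0\int(\pm X-\tau)_+^2d\mu_j\le\frac{2C_0\tau^{2-Q}}{(Q-1)(Q-2)}.$$
Chebyshev's inequality at the level $\tau(1+1/Q)$ gives
$$\mu_{j+1}\{X>\tau\}\le\frac CQ\tau^{-Q}\quad(\tau\ge1-\kappa/2),\qquad\mu_{j+1}\{X<-\tau\}\le\frac CQ\tau^{-Q}\quad(\tau\ge5).$$
For $\tau\le5$ we use instead
$$\mu_{j+1}\{X<-\tau-A/Q\}\le C_0(\tau+A/Q)^{-Q}\le2C_0e^{-A/5}\tau^{-Q}.$$
It follows that
$$\mu_{j+1}\{|X+A/Q|>\tau\}\le e^{-A/6}\tau^{-Q}\qquad\text{for }\tau\ge1-\kappa/4.$$
For smaller $\tau$, this follows from $|\mu_{j+1}|\le C_0$. We have proved (5.5) at $j+1$.

Finally, $\epsilon_K\le Q^3C_0^{K/Q}e^{-A\gamma K/(6Q)}\le Q^3e^{-K/Q}$ if $A$ is large. The largest $j\in\mathcal G$ has $\epsilon_j\le2\epsilon_K$. Now use (5.5) and (5.6). ∎

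We return to the setting of Section 4.1. In our applications $a_j\asymp1$. It is then enough to check (5.3) and (5.4) for $t\asymp1$, since they are trivial otherwise.

### 5.3. Scales of growing flux

For $f\in\{u,v\}$, put $S_j^f=\sup_{B^j}f$. Define
$$\lambda_j=1+\sum_{f\in\{u,v\}}\int\frac{(f-S_j^f)_+^{p-1}}{(r_j+|y|)^{n+sp}}\,dy,\qquad\omega_j=(r_j^{sp}\lambda_j)^{1/(p-1)}.$$
The sequence $\lambda_j$ is nondecreasing, and $\lambda_j\le Cm_j$.

**Lemma 5.3.** *For $f\in\{u,v\}$,*
$$S_{j-1}^f-S_{j+1}^f+\|f-S_j^f\|_{r_j}\le C\omega_j,\qquad\lambda_{j+1}\le C\lambda_j,\qquad T_j\asymp S_j^v+\omega_j.$$

*Proof.* Lemma 2.1, applied to $(f-S_j^f)_+$ in $B^{j-2}$, gives $S_{j-1}^f-S_j^f\le C\omega_j$. The function $S^f_{j-1}-f$ is a nonnegative supersolution in $B^{j-1}$. By (3.8),
$$\|S_{j-1}^f-f\|_{r_{j-1}}\le C(S_{j-1}^f-S_j^f+\omega_j)\le C\omega_j.$$
On $B^{j+1}$ this function is at least $S_{j-1}^f-S_{j+1}^f$. All three assertions follow. ∎

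**Proposition 5.4.** *For each $0<\delta\le sp/4$ there are $C,\alpha>0$ such that $\lambda_K\ge2^{\delta K}$ implies $\operatorname{osc}_K\le C2^{-\alpha K}$.*

*Proof.* Define
$$\phi_j=\omega_j+\sum_f(S_j^f-f),\qquad d\mu_j=r_j^{-n}\,\frac v{T_j}\Big(\frac{\phi_j}{\omega_j}\Big)^{p-2}\mathbf 1_{B^j}\,dx .$$
By Lemma 5.3, $|\mu_j|\le C$ and $\mu_{j+1}\le C\mu_j$. Put $\vartheta=2^{-\delta/2}$ and $\Theta=(2^{sp}\vartheta)^{1/(p-1)}>1$. For a constant $L$ fixed below, let
$$\mathcal G=\{j:\ L\le j<K,\ \lambda_i\le\vartheta^{j-i}\lambda_j\text{ for all }i\le j\}.$$
These are record times of the sequence $\log_2\lambda_j-\delta j/2$. Its increments are at most $C$, and its total increase is at least $\delta K/2-C$. Hence $\#\mathcal G\ge\gamma K$ for large $K$. For $j\in\mathcal G$ and $i\le j$, Lemma 5.3 gives
$$\omega_i+S_i^f-S_j^f\le C\Theta^{j-i}\omega_j,\qquad T_i\le C\Theta^{j-i}T_j.\tag{5.7}$$

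*A set of strong interaction.* Let $j\in\mathcal G$. By (5.7), the constant $1$ and the region outside $B^{j-L}$ contribute at most $C\vartheta^L\lambda_j$ to $\lambda_j$. Fix $L$ so that this is at most $\lambda_j/2$.

On $B^{j-L}$ we have $f-S_j^f\le C\omega_j$. Hence, for one $f\in\{u,v\}$, the inequality $f\ge S_j^f+c\omega_j$ holds on a subset of $B^{j-L}\setminus B^j$ of measure at least $cr_j^n$. Remove from this subset the points where $|u-S_j^u|+|v-S_j^v|>C_1\omega_j$. If $C_1$ is large, Lemma 5.3 and Chebyshev's inequality leave a set $E_j$ with $|E_j|\ge cr_j^n$.

For $x\in B^j$ and $y\in E_j$, we have both $G\ge c\omega_j$ and $G\ge\phi_j(x)-(C_1+1)\omega_j$. Therefore
$$G\ge c\phi_j(x),\qquad v(y)\ge cT_j.\tag{5.8}$$
For $j\in\mathcal G$, let $a_j$ be a median of $q$ on $E_j$. Put $a_0=1$, and $a_j=a_{j-1}$ for the remaining $j$. Each half of $E_j$ has $\mu_{j-L}$-measure at least $c$, so (5.3) holds.

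*The exterior term.* Let $j\in\mathcal G$ and $|x|<\frac34r_j$, and let $z,H$ be as in Lemma 5.1. For $y\in B^i\setminus B^{i+1}$ with $i<j$, (5.7) gives
$$G\le C\Theta^{j-i}\phi_j(x)\,\phi_i(y)/\omega_i .$$
The region outside $B^0$ contributes at most $C\le C\vartheta^j\lambda_j$ to the next integral. Summing over the annuli, we obtain
$$\int_{(B^j)^c}G^{p-2}z_+(y)\,k\,dy\le Cr_j^{-sp}T_j\phi_j(x)^{p-2}R_j^\pm(t).$$
Suppose that $z(x)>0$ and $\pm(t-a_j)>0$. On half of $E_j$ we have $z_-\ge c|t-a_j|T_j$. By (5.8),
$$\int_{(B^j)^c}Hk\,dy\ge cr_j^{-sp}T_j\phi_j(x)^{p-2}\big[\pm(t-a_j)-CR_j^\pm(t)\big].$$
Lemma 5.1, rescaled to $B^j$ with $\omega=\omega_j$, now gives (5.4) with $\iota_j=0$.

*Conclusion.* Take $j$ from Lemma 5.2. Using (5.7) on each annulus and $m_j\ge c\vartheta^{-j}$ outside $B^0$, we get
$$\|u-a_jv\|_{r_j}^{p-1}\le CT_j^{p-1}\big(R_j^+(a_j)+R_j^-(a_j)\big)\le CT_j^{p-1}2^{-\alpha K}.$$
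Corollary 3.3 bounds the oscillation on $B^{j+1}\supset B^K$. ∎

### 5.4. Thin scales

**Proposition 5.5.** *There are $\delta_0,C,\alpha>0$ such that $m_K\le2^{\delta_0K}$ implies $\operatorname{osc}_K\le C2^{-\alpha K}$.*

*Proof.* Under (B), the hypothesis is impossible for small $\delta_0$, by (4.2). Assume (A). We now take
$$d\mu_j=r_j^{-n}T_j^{-1}v\,\mathbf 1_{B^j}\,dx,\qquad a_j=\|u\|_{r_j}/T_j.$$
Again $|\mu_j|\le C$ and $\mu_{j+1}\le C\mu_j$. Put $b=\min\{1,p-2\}$. Let $\vartheta=\max\{1/2,2^{-\beta b}\}$ if $p>2$, and $\vartheta=1/2$ if $p=2$.

On $B^i$ we have $(\pm(u^{p-1}-(tv)^{p-1}))_+\le CT_i^{p-2}v\,(\pm(q-t))_+$. Summing over annuli and using $m_i\le m_j$, we get
$$\int\big(\pm(u^{p-1}-(tv)^{p-1})\big)_+d\pi_j\le Cm_jR_j^\pm(t).\tag{5.9}$$
The difference
$$m_{j+1}(a_{j+1}^{p-1}-t^{p-1})-m_j(a_j^{p-1}-t^{p-1})$$
is the integral of $u^{p-1}-(tv)^{p-1}$ against a positive measure bounded by $C\pi_j$. Thus (5.9) implies (5.3).

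The function $e$ in (4.4) vanishes if $p=2$. If $p>2$, then
$$e=\Big|\int_u^{tv}\big(J_p'(\xi-\tau)-J_p'(\tau)\big)d\tau\Big|\le C|u-tv|\,T_j^b\,(T_j+u+v)^{p-2-b}.$$
Since $T_i\le2^{\beta(j-i)}T_j$, the $i$-th annulus contributes at most $Cm_j2^{-\beta b(j-i)}\int|q-t|\,d\mu_i$ to the last integral in (4.4). The region outside $B^0$ contributes at most $CT_j^b\le Cm_j2^{-\beta bj}$. Together with (5.9), this gives
$$\pm\Sigma_j(t,x)\ge cm_j\big[\pm(t-a_j)-C_0\big(R_j^+(t)+R_j^-(t)\big)\big]\qquad\text{if }\pm(t-a_j)>0.\tag{5.10}$$
Apply Lemma 5.1 on $B^j$ with $\omega=T_j$, so that $\phi\asymp T_j$. By (4.3) and (5.10), inequality (5.4) holds with $\iota_j=1$ for every $j$. Here $C_0$ and $\vartheta$ depend only on $n,s,p$.

By (4.1) and Jensen's inequality, $|\mu_j|^{p-1}\le C\theta_j$. Also $\sum_{j<K}\theta_j\le C\log m_K\le C\delta_0K$. Hence
$$\sum_{j<K}M_j\le CK\delta_0^{1/(p-1)}.$$
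For small $\delta_0$, the set $\mathcal G=\{j<K:M_j\le1/(100C_0)\}$ has at least $K/2$ elements. Lemma 5.2 gives $j\in\mathcal G$ with
$$R:=R_j^+(a_j)+R_j^-(a_j)\le C2^{-\alpha K}.$$

Take $t=a_j\pm\eta$ with $\eta\ge4C_0R$. Then $R_j^+(t)+R_j^-(t)\le R+M_j\eta$, so the right side of (5.10) is at least $cm_j\eta$. After rescaling, Proposition 3.1 applies with $\lambda=c\eta$ and $\varepsilon\le CR^{1/(p-1)}$, provided $\eta$ is a suitable small power of $R$. It gives $|q-a_j|\le\eta$ on $\Omega\cap B^{j+1}$. ∎

### 5.5. Proof of (1.1)

Let $\delta=\min\{\delta_0,sp\}/4$, and let $K$ be large. If $\lambda_K\ge2^{\delta K}$, apply Proposition 5.4. Otherwise
$$\omega_j\le2^{\delta K/(p-1)}r_j^\beta\qquad\text{for all }j\le K.$$

Suppose first that $T_K\ge r_K^{\beta/2}$. Then $\omega_K\le r_K^{\beta/4}T_K$. With $t=S_K^u/S_K^v$, Lemma 5.3 gives $\|u-tv\|_{r_K}\le C\omega_K$. Corollary 3.3 yields $\operatorname{osc}_{K+1}\le C2^{-\alpha K}$.

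Suppose instead that $T_K<r_K^{\beta/2}$, and put $K'=\lfloor K/2\rfloor$. By Lemma 5.3,
$$T_{K'}\le CT_K+C\sum_{j=K'}^K\omega_j\le C2^{\delta K/(p-1)}r_{K'}^\beta.$$
Thus $m_{K'}\le C2^{\delta K}\le2^{\delta_0K'}$, and Proposition 5.5 applies at $K'$. This completes the proof of Theorem 1.2. ∎

## 6. Failure of the uniform Hölder estimate for $p<2$

In this section $1<p<2$, $sp<n$, and $k=|x-y|^{-n-sp}$. We write $[f]^p=\iint|\Delta f|^pd\nu$. We first approximate a prescribed subsolution by solutions in perforated sets. We then choose a subsolution with pairs of plateaus.

### 6.1. Perforated sets

The next lemma is a version of the homogenization results in [CM, F]. We include a proof.

**Lemma 6.1.** *Let $U$ be a finite union of balls with disjoint closures. Let $v\ge0$ be Lipschitz with compact support, positive in $U$, and zero on $\partial U$. Suppose that $\mathcal Fv=-g$ in $U$, where $0\le g\in L^\infty(U)$. Then there are open sets $\Omega_d\subset U$ such that the solutions $v_d$ in $\Omega_d$ with exterior data $v\mathbf 1_{U^c}$ have bounded energy and converge to $v$ in $L^p$ as $d\to0$.*

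*Proof.* Put $V=2g/v^{p-1}$. By convexity, $v$ is the unique minimizer of $[f]^p+\int_UV|f|^p$ among functions equal to $v$ outside $U$. Let
$$\mathrm{cap}=\inf\{[W]^p:\ W\in L^{np/(n-sp)}(\mathbb R^n),\ W=1\text{ on }B_1\}>0.$$
By truncation, dilation, cutoff, and mollification, we may restrict the infimum to $W\in C_0^\infty$ with $0\le W\le1$ and $W=1$ near $\overline{B_1}$.

Put $V_d=\min\{V,d^{-sp/2}\}$. From each cube $Q\subset U$ of the grid of side $d$, remove the closed concentric ball whose radius $a_Q$ satisfies
$$\mathrm{cap}\cdot a_Q^{n-sp}=\int_QV_d.$$
Remove nothing if $a_Q=0$. This defines $\Omega_d$. Note that $a_Q/d\to0$ uniformly.

For the upper bound, put $e_d=\sum_Q(\sup_Qv)\,W((x-x_Q)/a_Q)$, where $x_Q$ is the center of $Q$. Then $(v-e_d)_+$ is a competitor for $v_d$, and $e_d\to0$ in measure. The summands are nonnegative with disjoint supports, so
$$[e_d]^p\le\frac{[W]^p}{\mathrm{cap}}\int_UV_d\,(v+Cd)^p.$$
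The Brezis–Lieb lemma [BL] gives $[v-e_d]^p=[v]^p+[e_d]^p+o(1)$. Optimizing in $W$, we get
$$\limsup_{d\to0}\,[v_d]^p\le[v]^p+\int_UVv^p.$$

For the lower bound, let $f$ be a subsequential $L^p$ limit of $v_d$. Consider functions on the cube of side $L$ centered at $0$ that have mean zero and equal $1$ on $B_1$. Their energy on that cube is at least $\mathrm{cap}-o(1)$ as $L\to\infty$. This follows from the scale-invariant Sobolev–Poincaré inequality, local compactness, and Fatou's lemma.

Apply this fact to $1-v_d/\bar v_Q$, where $\bar v_Q$ is the mean of $v_d$ on $Q$. It gives
$$\iint_{Q\times Q}|\Delta v_d|^pd\nu\ge(1-o(1))\,\bar v_Q^{\,p}\int_QV_d.$$
Sum over $Q$, and use Fatou's lemma both there and on the pairs with $|x-y|>\sqrt n\,d$. We obtain $\liminf[v_d]^p\ge[f]^p+\int_UVf^p$. Hence $f=v$. ∎

### 6.2. The construction

Let $\psi$ be radial, equal to $1$ on $B_{1/2}$ and to $0$ outside $B_1$, and smooth with negative radial derivative in between. Near the two ends of the transition, let it equal $1-(|x|-\frac12)^\gamma$ and $(1-|x|)^\gamma$, where $\gamma=\beta+2$.

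We claim that $\mathcal F\psi\in L^\infty$. Let $x$ be at distance $d$ from the nearer of the two spheres. For $|x-y|\ge d/2$ we have $|\Delta\psi|\le C|x-y|^\gamma$, and $\gamma(p-1)>sp$. Closer points matter only if $x$ is in the transition region. There we subtract the odd term $J_p(\nabla\psi(x)\cdot(x-y))$ and use $|J_p(a+b)-J_p(a)|\le C|a|^{p-2}|b|$. The contribution is at most $Cd^{\gamma(p-1)-sp}$. The truncated integrals are thus uniformly bounded, which proves the claim.

Integration in the variable $\psi$ also shows that, for some $\delta>0$,
$$\sup_{0\le\xi\le1/2}\int_{B_1}\big(\psi\,|\psi-\xi|^{p-2}\big)^{1+\delta}<\infty.\tag{6.1}$$

Suppose that (1.1) holds uniformly with some $C,\alpha$. Fix $N$ with $N(2-p)>3(n+sp)$, and then fix $K\ge2$ with $2(K-1)\alpha>N$. Let $\varrho\to0$, and in this section put $r_j=\varrho^{2j}$ and $\epsilon=\varrho^N$. For a unit vector $e$, define
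$$P_0^\pm=B_1(\pm3e),\qquad P_j=B_{r_j}(2r_je),\qquad P_1'=B_{r_1}(e/2),\qquad P_j'=B_{r_j}(\varrho^{2j-3}e)\quad(j\ge2),$$
where $1\le j\le K$. We say that $P_j$ and $P_j'$ have *generation* $j$, and we put $P_0=P_0^+\cup P_0^-$. Let $U$ be the union of the balls of generations $1,\dots,K$.

On each ball $B_r(x_0)$ of $U$, put $v=r^\beta\psi((x-x_0)/r)$. On $P_0^\pm$, put $v=M\psi(x\mp3e)$. Elsewhere put $v=0$. On a given ball of $U$, the bump on that ball contributes at most $C$ to $\mathcal Fv$. The other bumps contribute bounded nonpositive amounts, and $P_0$ contributes at most $-cM^{p-1}$. Thus Lemma 6.1 applies for a large $M$ independent of $\varrho$.

Let $u_d$ be the solution in $\Omega_d$ whose data are those of $v_d$, multiplied by $1+\epsilon$ on $P_0^+$. By comparison, $v_d\le u_d\le(1+\epsilon)v_d$. The energies are bounded, so along a subsequence $v_d\to v$ and
$$u_d\to u=(1+\epsilon h)v\quad\text{almost everywhere},\qquad0\le h\le1.$$
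Estimate (1.1) passes to the limit. It gives
$$\operatorname{osc}_{P_{K-1}\cup P_K}h\le Cr_{K-1}^\alpha/\epsilon\longrightarrow0\qquad\text{as }\varrho\to0.\tag{6.2}$$

Along a subsequence $\varrho\to0$, define for $1\le j\le K+1$
$$\mathfrak m_j=\lim\int_{P_0\cup\dots\cup P_{j-1}}\frac{v^{p-1}}{|y|^{n+sp}}\,dy,\qquad\mathfrak m_j\mathfrak a_j=\lim\int_{P_0\cup\dots\cup P_{j-1}}\frac{hv^{p-1}}{|y|^{n+sp}}\,dy.$$
Each ball contributes a fixed positive amount to $\mathfrak m_j$. Define $\mathfrak m_0,\mathfrak a_0$ by integrating over $P_0$, with $|y-e/2|$ in place of $|y|$. Since $h=\mathbf 1_{P_0^+}$ on $P_0$, we have $\mathfrak a_0>\frac12=\mathfrak a_1$.

### 6.3. Proof of Theorem 1.3

Fix $1\le j\le K$ and $\tau\in[-1,2]$. Put $t=1+\epsilon\tau$ and $O=P_j\cup P_j'$. Test the difference of the equations for $tv_d$ and $u_d$ with $(tv_d-u_d)_+\mathbf 1_O$.

The integrand is nonnegative unless one point lies in $O$ and the other in a ball of another generation. Among the nonnegative terms, keep only the pairs from the two plateaus of generation $j$. Let $d\to0$ by dominated convergence. On the plateaus $\Delta v=0$, so with $w=(tv-u)_+\mathbf 1_O$ we obtain
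$$\iint_{\text{plateaus}}|\Delta w|^pd\nu+\int_Ow(x)\int_{\text{other generations}}\Xi(x,y)\,k\,dy\,dx\le0,\tag{6.3}$$
where
$$\Xi=J_p(u(y)-tv(x))-J_p(tv(y)-tv(x)),\qquad|\Xi|\le C\epsilon\,v(y)\,|v(x)-v(y)|^{p-2}.$$

The balls of later generations lie at distance at least $cr_j$ from $O$. Integrating first in $x$ and using (6.1), we see that they contribute $O(\epsilon^2r_{j+1}^{n+\beta})=o(\epsilon^2r_j^{n+\beta})$.

On a ball of an earlier generation, $v(x)$ is negligible compared with the height of the bump. By (6.1) and Vitali's theorem, we may replace $\Xi/\epsilon$ by $(p-1)(h(y)-\tau)v(y)^{p-1}$. The error in the inner integral is $o(1)$, uniformly in $x\in O$.

A ball whose distance from $x$ is much larger than its radius contributes $o(1)$. Thus $P_j$ receives contributions from $P_0,\dots,P_{j-1}$. For $j\ge2$, the ball $P_j'$ receives contributions only from $P_0,\dots,P_{j-2}$. The ball $P_1'$ receives the contribution of $P_0$ at the point $e/2$.

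Let $h_j,h_j'$ be the restrictions of $h$ to $P_j,P_j'$, rescaled to $B_1$. Put $w_j=(\tau-h_j)_+$ and $w_j'=(\tau-h_j')_+$. The distance between $P_j$ and $P_j'$ is at most $C\varrho^{-3}r_j$. Dividing (6.3) by $(p-1)\epsilon^2r_j^{n+\beta}$ gives
$$c\,\epsilon^{p-2}\varrho^{3(n+sp)}\iint_{B_{1/2}^2}|w_j(x)-w_j'(y)|^p\,dx\,dy+\mathfrak m_j(\mathfrak a_j-\tau)\int w_j\psi+\mathfrak m_{j-1}(\mathfrak a_{j-1}-\tau)\int w_j'\psi\le o(1).\tag{6.4}$$
By the choice of $N$, the first coefficient tends to infinity.

We claim that $\mathfrak a_{j-1}>\mathfrak a_j$ implies $\mathfrak a_{j+1}>\mathfrak a_j$. Taking $\tau<\mathfrak a_j$ in (6.4) shows that $(\mathfrak a_j-h_j)_+\to0$ in measure. Since
$$\mathfrak m_{j+1}(\mathfrak a_{j+1}-\mathfrak a_j)=\lim\int_{B_1}\frac{(h_j-\mathfrak a_j)\,\psi^{p-1}}{|y+2e|^{n+sp}}\,dy,$$
we have $\mathfrak a_{j+1}\ge\mathfrak a_j$. Equality would force $h_j\to\mathfrak a_j$ in measure.

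Suppose that equality holds, and take $\tau=\mathfrak a_j+\sigma$ with $\sigma>0$ small. Then $w_j\to\sigma$. The first term in (6.4) stays bounded, so also $w_j'\to\sigma$ on $B_{1/2}$. Hence
$$\mathfrak m_{j-1}(\mathfrak a_{j-1}-\mathfrak a_j-\sigma)\,\sigma\,|B_{1/2}|\le\mathfrak m_j\sigma^2\int\psi .$$
This is false for small $\sigma$, and the claim follows. Testing with $(u_d-tv_d)_+\mathbf 1_O$ shows in the same way that $\mathfrak a_{j-1}<\mathfrak a_j$ implies $\mathfrak a_{j+1}<\mathfrak a_j$.

The increments $\mathfrak a_{j+1}-\mathfrak a_j$ are therefore nonzero and alternate in sign. By (6.2), however, $h$ converges along a subsequence to a single constant $\mathfrak a$ on $P_{K-1}\cup P_K$. Then $\mathfrak a_K$ is a convex combination of $\mathfrak a_{K-1}$ and $\mathfrak a$, and $\mathfrak a_{K+1}$ is a convex combination of $\mathfrak a_K$ and $\mathfrak a$. The last two increments cannot have opposite signs. This contradiction proves Theorem 1.3. ∎

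## 7. Concluding remarks and further research

Two questions remain open for $1<p<2$. First, we do not know whether the modulus in (1.2) is optimal. Second, the sets used in Section 6 are finely perforated. Theorem 1.3 therefore does not exclude a Hölder estimate in Lipschitz or Reifenberg flat domains, where we have proved only (1.2). The argument of Section 5 would require an upper bound for the cutoff term in (5.1), whose coefficient $G^{p-2}$ is then singular. Theorem 1.3 also leaves out the case $n=1$, $sp\ge1$.
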